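\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}\newcommand{\fG}{\mathfrak G}\newcommand{\sS}{\mathsf S}
\newcommand{\Sk}{\operatorname{Sk}}

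\title[Skein Modules for Langlands Dual Groups]{Skein Modules of Three-Manifolds for Langlands Dual Groups of Type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
This paper proves the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov for every semisimple group of type $A$ and every closed oriented $3$-manifold $M$. In particular, at a generic value of the parameter, the $SL_N$ and $PGL_N$ skein modules of $M$ have the same dimension for all $N$. The proof twists the $SL_N$ skein algebra of a Heegaard surface by its first homology, and shows that the resulting presentation of the skein module is invariant under the modular transformation of the parameter.
\end{abstract}
\maketitle

{\bf MSC2020 Classification}: 57K31, 17B37, 39A13

\section{Introduction}

To a reductive group $G$ and an oriented three-manifold $M$ one attaches a vector space $\Sk_G(M)$. It is spanned by ribbon graphs in $M$ colored by representations of the quantum group of $G$, modulo the relations that hold inside a ball. For $G=SL_2$ it is the Kauffman bracket skein module. In this paper $M$ is closed and the quantum parameter is transcendental, so $\Sk_G(M)$ is finite dimensional \cite{GJS}. Ben-Zvi, Gunningham, Jordan and Safronov conjectured that for semisimple $G$ its dimension is unchanged when $G$ is replaced by the Langlands dual group $G^\vee$ \cite[Conjecture 1.1]{Jo}.

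Our starting point is a method of March\'e \cite{Ma} and of Frohman, Kania-Bartoszynska and L\^e \cite{FKL} for comparing two skein theories whose braidings differ by a fourth root of unity. One skein algebra of a surface is the diagonal part of the tensor product of the other with a twisted group algebra $\cA$ of first homology. In \cite{FKL} the isomorphism is written in terms of the writhe of a diagram and carried to a three-manifold through a Heegaard splitting, where it becomes a question about two isotropic subgroups of homology. We apply the same two steps to $SL_N$ and $GL_N$, whose braidings differ by a power of the parameter. {\bf Proposition \ref{diag}} gives
\be \cL_{GL_N}\cong(\cL_{SL_N}\otimes\cA)_0 .\ee
The isotropic subgroups can then be moved in the factor $\cA$ alone. This isolates numbers $d(a,b)$, for $a,b\in H_1(M;\bZ_N)$, from which the dimensions for all central quotients of $SL_N$ are assembled. {\bf Theorem \ref{refined}} states that
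\be d(a,b)=d(-b,a).\ee
It implies our main result, in which neither the rank nor the manifold is restricted.

\medskip
{\bf Theorem \ref{main}} {\em Let $G$ be a connected semisimple group whose simple factors are all of type $A$. For every closed oriented three-manifold $M$, the vector spaces $\Sk_G(M)$ and $\Sk_{G^\vee}(M)$ are isomorphic.}
\medskip

For example, $SL_N/\mu_k$ and $SL_N/\mu_{N/k}$ give the same dimension for every divisor $k$ of $N$. The gain from passing to $GL_N$ is that the module of a handlebody becomes a localized Fock space, and mapping classes become products of Gaussians and quantum dilogarithms. Expressions of that kind are invariant under the modular transformation of the parameter, which exchanges $a$ and $b$.

The evidence in \cite{Jo} consists of special manifolds for which the two sides are computed separately, and the statement is still listed as a conjecture in \cite{Bai}. Pei \cite{Pe} argues on physical grounds that it can fail; any failure must lie outside type $A$. Park \cite{Pa} conjectures that a modular cocycle realizes the duality. In another direction, Detcherry \cite{De} extends \cite{FKL} to manifolds with $2$-torsion.

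Several tools are borrowed. The modular double is due to Faddeev \cite{Fa}, and our spaces of test functions follow Fock and Goncharov \cite{FG}. Relating $q$-difference modules at modular dual parameters is a theme of Garoufalidis and Wheeler \cite{GW} and of Kontsevich and Soibelman \cite{KS}. The Fock model is a form of Hayashi's oscillator representation \cite{Ha}, and Proposition \ref{alek} is a form of Alekseev's map \cite{Al,BFR}. Schrader and Shapiro \cite{SS} factor Dehn twists into dilogarithms in a cluster setting.

The sections are arranged as follows. Section \ref{skein} reviews Heegaard splittings and defines $d(a,b)$. Section \ref{tori} introduces a group of birational maps of quantum tori, and Section \ref{double} proves its modular invariance. Section \ref{mat} treats quantum matrices. Section \ref{gl} shows that mapping classes belong to this group. Section \ref{proof} proves the two theorems and ends with the limits of the method.

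\section{Skein modules and Heegaard splittings}\label{skein}

This section reduces the conjecture to a symmetry of a function on homology.

The quantum parameter is a transcendental number $s$ with a fixed choice of roots, and $q=s^2$. Dimensions do not depend on the choice of $s$. We let the ribbon twist act on the simple module $V_\lambda$ by
\be\label{theta} \theta_\lambda=(-1)^{(\lambda,2\rho)}s^{(\lambda,\lambda+2\rho)}.\ee
Dropping the sign multiplies the value of a diagram by $(-1)^r$, where $r$ is the rotation number of the strands with $(\lambda,2\rho)$ odd. A spin structure defines this sign for graphs in $M$, so both conventions give isomorphic skein modules, as in \cite{Ba}.

Let $H$ be a ball with $g$ handles. Their feet stand in a row, and the $i$th handle joins feet $2i-1$ and $2i$. Let $\mathsf m_i$ be its meridian, $\mathsf l_i$ its standard longitude, and $\mathsf c_i$ the curve around feet $2i$ and $2i+1$. Twists along these curves generate the mapping class group of $\partial H$ \cite{Li}. Let $\Sigma$ be $\partial H$ minus an open disk that misses them, with a boundary interval called the {\bf gate}.

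The {\bf internal skein algebra} $\cL_G$ is spanned by ribbon graphs in $\Sigma\times[0,1]$ that may end at the gate, where they carry a vector called a state. Mapping classes of $\Sigma$ act on it. The handlebody gives a left module $\cN_G$, and its mirror image gives a right module $\cN^r_G$. Write ${}^\varphi\cN$ for a module $\cN$ on which $x$ acts as $\varphi^{-1}(x)$, and put $\cO_G=\bigoplus_\lambda V_\lambda^*\otimes V_\lambda$.

\begin{fact}[\cite{BBJ,GJS}]\label{gjs}
\begin{enumerate}
\item If $\Sigma$ retracts onto $2g$ disjoint arcs based at the gate, multiplying colored and stated copies of these arcs gives a bijection $\cO_G^{\otimes2g}\to\cL_G$. The cores of the handles likewise give $\cN_G\cong\cO_G^{\otimes g}$.
\item The modules $\cN_G$ and $\cN_G^r$ are generated by the empty skein, subject only to the relations that skeins avoiding the handles act on it by their value in the ball.
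\item If $M$ is glued from $H$ and its mirror image by $\varphi$, then $\Sk_G(M)\cong\cN^r_G\otimes_{\cL_G}{}^\varphi\cN_G$.
\end{enumerate}
\end{fact}

These objects are representations of the adjoint form of the quantum group. The tensor product in (3) is a trivial representation, so any fiber functor may be used to compute it.

An algebra $\cL$ graded by an abelian group $\Gamma$ is {\bf strongly graded} if $1\in\cL^h\cL^{-h}$ for all $h$. Let $\cN_1$ and $\cN_2$ be a right and a left module, graded by $\Gamma/\ell_1$ and $\Gamma/\ell_2$. Let $\sum x_k\otimes x_k'$ correspond to $1$ under the isomorphism $\cL^h\otimes_{\cL^0}\cL^{-h}\cong\cL^0$. Then $\Gamma$ acts on $\cN_1\otimes_{\cL^0}\cN_2$ by $h(v\otimes v')=\sum vx_k\otimes x'_kv'$. For $x\in\cL^h$ this gives $h(v\otimes xv')=vx\otimes v'$. Hence the coinvariants are the tensor product over $\cL$, and sorting by orbits yields
\be\label{graded} \cN_1\otimes_\cL\cN_2\cong\bigoplus_{h\in\Gamma/(\ell_1+\ell_2)}\big(\cN_1^h\otimes_{\cL^0}\cN_2^0\big)_{\ell_1\cap\ell_2}.\ee

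Let $\tilde G=\prod SL_{N_j}$ and $Z=\prod\bZ_{N_j}$, with the perfect pairing $\sum x_jy_j/N_j\in\bQ/\bZ$. The algebra $\cL_{\tilde G}$ is graded by $H_1(\Sigma;Z)$. The antipode identity on each arc shows that the grading is strong. For the modules in Fact \ref{gjs}(3) we have $\ell_1\cap\ell_2=H_2(M;Z)$, and the sum in \eqref{graded} runs over $Q=H_1(M;Z)$. The intersection pairing makes $Q$ the dual group of $H_2(M;Z)$.

\begin{definition} For $a,b\in Q$, let $d(a,b)$ be the multiplicity of the character $k\mapsto e^{2\pi i\,b\cdot k}$ of $H_2(M;Z)$ in $\cN_1^a\otimes_{\cL^0}\cN_2^0$. \end{definition}

A central quotient $G$ of $\tilde G$ is determined by the image $C\subset Z$ of its weight lattice, and $G^\vee$ corresponds to $C^\perp$. Let $Q_C$ be the image of $H_1(M;C)$ in $Q$.

\begin{prop}\label{count}
$\displaystyle \dim\Sk_G(M)=\frac{|Q|}{|Q_C|\,|Q_{C^\perp}|}\sum_{a\in Q_C,\ b\in Q_{C^\perp}}d(a,b).$
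\end{prop}

\proof The algebra $\cL_G$ and its modules are the parts of those for $\tilde G$ with degrees in $H_1(\Sigma;C)$. By \eqref{graded}, the dimension is the sum of $d(a,b)$ over $a\in H_1(M;C)$ and over the $b\in Q$ that annihilate $H_2(M;C)$. These $b$ form $Q_{C^\perp}$. Finally $|H_1(M;C)|=|H_2(M;C)|=|Q|/|Q_{C^\perp}|$. \qed

\section{Quantum tori}\label{tori}

In this section we define the birational maps to which the duality applies, and give rules for recognizing them.

Give $\Lambda=\bZ^n\oplus\bZ^n$ the form $\langle(k,m),(k',m')\rangle=m\cdot k'-k\cdot m'$. The {\bf quantum torus} $\bT=\bT_n$ has basis $X_\lambda$, with $X_\lambda X_\mu=s^{\langle\lambda,\mu\rangle}X_{\lambda+\mu}$. Let $\cK=\cK_n$ be its division ring of fractions. With $\epsilon_j$ the standard basis, put $u_j=X_{(\epsilon_j,0)}$, $Y_j=X_{(0,\epsilon_j)}$ and
\be y_j=-s^{-1}Y_j,\qquad \partial_j=u_j^{-1}(1-y_j)=X_{(-\epsilon_j,0)}+X_{(-\epsilon_j,\epsilon_j)}.\ee
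Let $\cW_{m,n}$ be generated by all $u_j$ and $y_j^{\pm1}$, by $\partial_j$ for $j\le m$, and by $u_j^{-1}$ for $j>m$. It is central simple, being a tensor product of quantum tori and localized $q$-Weyl algebras.

For $t\in(\bC^*)^{n-m}$, let $\cF_t$ be the left $\cW_{m,n}$-module generated by a vector killed by $\partial_j$ for $j\le m$ and by $Y_j-t_j$ for $j>m$. Let $\cF^r_t$ be the right module with the same presentation. Both are simple. For $m=n$ we omit $t$. The {\bf Fock space} $\cF$ has a basis $|\nu\rangle$, $\nu\in\mathbb N^n$, in which
\[ u_j|\nu\rangle=|\nu+\epsilon_j\rangle,\qquad y_j|\nu\rangle=q^{\nu_j}|\nu\rangle,\qquad \partial_j|\nu\rangle=(1-q^{\nu_j})|\nu-\epsilon_j\rangle .\]

The {\bf mutation} $\mathsf r_j$ sends $u_j\mapsto\partial_j$ and $Y_j\mapsto Y_j^{-1}$, and fixes the other variables. It sends $\partial_j$ to $X_{(\epsilon_j,-\epsilon_j)}$. So it preserves $\cW_{m,n}$ for $j\le m$, and its square comes from $Sp(\Lambda)$.

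\begin{definition} Let $\fG$ be the group of automorphisms of $\bigcup_n\cK_n$ generated by the groups $Sp(\Lambda)$, the rescalings $X_\lambda\mapsto(-s)^{c(\lambda)}X_\lambda$ for $c:\Lambda\to\bZ$ linear, and the mutations. An automorphism of $\cK_n$ {\bf lies in} $\fG$ if its extension by the identity on the other variables does. A {\bf coordinate} is an element of the $\fG$-orbit of $u_1$. \end{definition}

If $w$ is a coordinate, so are $w^{-1}$ and $-sw$. Put $\Psi(x)=\prod_{j\ge0}(1-q^jx)$, viewed as a power series. For each coordinate $w$ there are elements $\tau_w,\psi_w\in\fG$ such that
\be\label{taupsi} wx=q^kxw\quad\Longrightarrow\quad \tau_w(x)=s^{k^2}xw^k,\qquad \psi_w(x)=x\,\Psi(q^kw)/\Psi(w).\ee
Indeed, we may take $w=qy_1$. Then $x$ is $u_1^k$ times an element of the centralizer of $w$, which is generated by $y_1$ and the other variables. The map $\tau_w$ is a transvection composed with a rescaling, and $\psi_w$ is $\mathsf r_1$ composed with $(u_1,Y_1)\mapsto(u_1^{-1},Y_1^{-1})$.

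\begin{lemma}\label{rules} Let $x$ and $w$ be coordinates.
\begin{enumerate}
\item If $wx=qxw$, then $-xw$ and $x+w$ are coordinates.
\item If $x$ and $w$ involve disjoint sets of variables, then $xw$ is a coordinate.
\item If $xw=wx$ and some coordinate $c$ satisfies $c\,xw=q^{\pm1}xw\,c$, then $xw$ is a coordinate.
\end{enumerate}
\end{lemma}

\proof (1) We have $\tau_w(x)=sxw$. Similarly $w'=-x^{-1}w$ is a coordinate, and $\psi_{w'}^{-1}(x)=x+w$.

(2) After permuting the unused variables, $x$ and $w$ are made into monomials by elements of $\fG$ that involve disjoint variables.

(3) Let $u,Y$ be a new pair of variables. By (2), $xu$, $wY$ and $cu$ are coordinates. So is $\tau_{wY}(xu)=xw\cdot suY$, and a symplectic change of the new pair turns it into $xwu$. We may assume that the exponent is $+1$. Then $xw=\tau_c\tau_{cu}^{-1}(xwu)$. \qed

\begin{lemma}\label{doublet} Let $E,F,K$ be coordinates with $KF=qFK$, and let $x,x'$ satisfy
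\begin{align*} Ex-xE&=(1-q)x', & Ex'&=qx'E, & Kx&=qxK,\\ Fx'-x'F&=(1-q)xK, & Fx&=xF, & Kx'&=x'K.\end{align*}
Then $x$ is a coordinate if and only if $x'$ is. \end{lemma}

\proof The element $x+x'E^{-1}$ commutes with $E$, and $x'-qxKF^{-1}$ commutes with $F$. So \eqref{taupsi} gives
\be\label{db} \psi_E^{-1}(x)=x+x',\qquad \psi_F(x')=x'-xK=\tau_{-K/s}(x+x').\ee \qed

A {\bf Gaussian} is a product of diagonal operators $s^{\pm c(\nu)^2}$ and $(-s)^{c(\nu)}$ on $\cF$, where the $c$ are integral linear forms. Examples are $q^{c(\nu)c'(\nu)}$ and $(-1)^{c(\nu)}q^{\binom{c(\nu)}2}$. Conjugation by a Gaussian is a symplectic map composed with a rescaling.

\begin{lemma}\label{oper} Let $\sigma$ be a product of Gaussians and of operators $\Psi(w)^{\pm1}$ on $\cF$. Suppose each $w$ is a coordinate and is a scalar multiple of $u_j\partial_k$, $j\ne k$, times a monomial in the $y$'s. Then there is an automorphism $\gamma$ of $\cK_n$ lying in $\fG$ with $\gamma(x)=\sigma x\sigma^{-1}$ whenever $x$ and $\sigma x\sigma^{-1}$ are in $\cW_{n,n}$. \end{lemma}

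\proof We use a rank construction as in \cite{El}. Let $\mathfrak R$ be the quotient of $\prod_r\operatorname{End}(\cF_{\le r})$ by the sequences of rank $O(r^{n-1})$, where $\cF_{\le r}$ is the part of degree at most $r$. Truncation is a homomorphism to $\mathfrak R$ on the algebra generated by $\cW_{n,n}$ and the degree preserving operators.

The lexicographically leading part of a nonzero $x\in\cW_{n,n}$ sends $|\nu\rangle$ to $p(q^\nu)|\nu+\lambda\rangle$, with $p$ a nonzero Laurent polynomial. Only $O(r^{n-1})$ of the relevant values of $p$ vanish, so $x$ is invertible in $\mathfrak R$. Thus $\cK_n\subset\mathfrak R$.

Each $w$ is locally nilpotent and preserves degree. It commutes up to powers of $q$ with $\partial_k$, with $u_l$ for $l\neq k$, and with all $y_l$. These generate $\cK_n$, so conjugation by $\Psi(w)$ induces $\psi_w$. Now compose inside $\mathfrak R$. \qed

Suppose $R\subset\cK$ is a subalgebra, $0\ne x\in R$, and conjugation by $x$ is locally finite on the elements of $R$. For $r\in R$, the element $xrx^{-1}$ is a combination of the $x^{-j}rx^j$ with $j\geq0$, and symmetrically. So the powers of $x$ form a two-sided Ore set, and $R[x^{-1}]I$ is two-sided for every ideal $I$ of $R$. Below, a {\bf localization} is a finite succession of such steps.

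\section{The modular double}\label{double}

This section contains all of the analysis. Fix $\hbar>0$ such that
\be s=e^{\pi i\hbar^2}\quad\text{and}\quad s'=e^{-\pi i/\hbar^2}\ee
are transcendental. In particular $\hbar^2$ is irrational. Fix an automorphism of the field $\bC$ taking $s$ to $s'$. A prime on an algebra or module denotes its conjugate under this automorphism.

\begin{theorem}\label{dual} Let $\cW=\cW_{m,n}$, and let $\gamma$ be an automorphism of $\cK_n$ lying in $\fG$. Let $\cB\subset\cK_n$ be a simple $\cW$-bimodule, with right action through $\gamma$. For $\alpha,\beta\in\bQ^{n-m}$ put
\[ t_j=e^{2\pi i(\alpha_j\hbar^2+\beta_j)},\qquad \tilde t_j=e^{2\pi i(\alpha_j+\beta_j\hbar^{-2})}.\]
Then $\cF^r_t\otimes_\cW\cB\otimes_\cW\cF_1\cong\cF^r_{\tilde t}\otimes_{\cW'}\cB'\otimes_{\cW'}\cF_1$. \end{theorem}

The proof uses four lemmas. A $\bT$-module is {\bf holonomic} if it is finitely generated of Gelfand--Kirillov dimension at most $n$. Let $R=\bC[Y_1^{\pm1},\dots,Y_n^{\pm1}]$. The first lemma adapts an argument from \cite{BS,BG}.

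\begin{lemma}\label{noether} Given finitely many holonomic modules over $\bT$ or $\bT'$, there is a symplectic change of basis after which all are finitely generated and projective over $R$ or $R'$. \end{lemma}

\proof Let $p$ be one of finitely many generators. Call $\xi\in\Lambda_\bR^*$ good if it has a unique maximum on the support of some $w\in\bT$ with $wp=0$. Let $V\subset\Lambda^*_\bR$ be a rational subspace of dimension greater than $n$. Choose a sublattice of rank $n+1$ meeting $V^\perp$ trivially. By the growth bound, it supports some $w\ne0$ with $wp=0$. This $w$ shows that the elements of $V$ are good outside finitely many proper rational subspaces. Repeating, all forms are good outside finitely many subspaces of dimension at most $n$.

Choose a primitive Lagrangian $B\subset\Lambda$ whose annihilator meets these subspaces trivially, for every generator. Give $\Lambda/B$ a Euclidean norm. Its unit sphere consists of good forms. By compactness, finitely many $w$ witness this, with the maximum exceeding the other values by a uniform amount. If $\lambda$ is long in $\Lambda/B$, multiply the witness for its direction by a monomial so that the maximal term becomes $X_\lambda$. This writes $X_\lambda p$ in terms of $X_\mu p$ with $\mu$ shorter. Hence the modules are finite over the span of $B$, which we move to $R$.

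The locus where such a module is not locally free is closed, proper and invariant under $q^{\bZ^n}$. So it is empty. \qed

Thus nonzero holonomic modules have dimension exactly $n$ and finite length. Their multiplicities are additive positive integers. By Bernstein's argument, a module with an exhaustive compatible filtration of growth $O(k^n)$ is holonomic (compare \cite{Sab}).

Let $\mathcal Z=\{i(j+\frac12)\hbar+i(j'+\frac12)\hbar^{-1}:j,j'\in\mathbb N\}$. The strip of width $k$ in $\bC^n$ is the set where all $|\operatorname{Im}z_j|\le k$. Let $p_k(z)$ be the product of the $z_j-\zeta$ with $j\le m$, $\zeta\in\mathcal Z$ and $|\zeta|\le k$. Let $\cS_m$ be the Fr\'echet space of meromorphic functions $f$ such that, for each $k$, the function $p_kf$ is holomorphic near the strip of width $k$ and
\[ \|f\|_k=\sup e^{k|\operatorname{Re}z|}|p_kf|<\infty,\]
the supremum being over that strip. Let $X_{(k,l)}$ act by
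\be f(z)\mapsto e^{2\pi\hbar\, l\cdot(z-i\hbar k/2)}f(z-i\hbar k).\ee
This makes $\cS_m$ a left $\cW$-module, since $1-y_j$ cancels the poles that $u_j^{-1}$ would move out of $\mathcal Z$. The same formula with $\hbar^{-1}$ gives a commuting right action of $\cW'$. So the continuous dual $\cE_m$ is a $(\cW',\cW)$-bimodule. For a left $\cW$-module $P$ define
\be \sS P=\cE_m\otimes^{\mathbb L}_\cW P\,[-n].\ee

The bimodules have three kinds of symmetry.
\begin{itemize}
\item[(S1)] Fourier transforms, the multipliers $e^{\pi iz_j^2}$ and $GL_n(\bZ)$ preserve $\cS_0$. They realize $Sp(\Lambda)$ on $\bT$ and $\bT'$ simultaneously.
\item[(S2)] For linear $c:\Lambda\to\bC$, a translation and an exponential multiplier rescale $X_\lambda$ by $e^{2\pi\hbar c(\lambda)}$ in $\bT$ and by $e^{2\pi c(\lambda)/\hbar}$ in $\bT'$. The value $c(\lambda)=\frac i2(\hbar-\hbar^{-1})$ gives $-s$ and $-s'$.
\item[(S3)] Faddeev's function $\Phi$ has simple poles on $\mathcal Z$, simple zeros on $-\mathcal Z$, and no others. It satisfies
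\[ \Phi(z-\tfrac i2\hbar^{\pm1})=(1+e^{2\pi\hbar^{\pm1}z})\Phi(z+\tfrac i2\hbar^{\pm1}),\]
and $\Phi^{\pm1}$ grow at most exponentially at the ends of horizontal strips \cite{FKV}. So for $j\le m$ the map $f\mapsto\Phi(z_j)f(\dots,-z_j,\dots)$ is an automorphism of $\cS_m$ realizing $\mathsf r_j$ on both sides.
\end{itemize}

Let $\cM$ be the algebra of entire functions of at most exponential growth in each strip. It contains $R$ and $R'$ and acts on $\cE_0$. It embeds in $\cE_0$ by integration over $\bR^n$. Put $\Pi=i\hbar\bZ^n$ and $\Pi'=i\hbar^{-1}\bZ^n$. A $\bT$-module is a $\Pi$-equivariant $R$-module. By Poincar\'e duality for $\Pi$,
\[ \sS P=\mathrm R\Gamma(\Pi,\cE_0\otimes^{\mathbb L}_RP)\qquad(m=0).\]

\begin{lemma}\label{basic}
\begin{enumerate}
\item $\cE_m\otimes_\cW\bT=\cE_0=\bT'\otimes_{\cW'}\cE_m$.
\item For $\zeta\in\bC^n$, the Koszul complex of the multipliers $e^{2\pi z_j/\hbar}-e^{2\pi\zeta_j/\hbar}$ on $\cE_0$ has cohomology only in degree $0$. There it has as a basis the evaluations at the points of $\zeta+\Pi$.
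\item $\mathrm R\Gamma(\Pi,\cE_0)=R'$.
\end{enumerate}
\end{lemma}

\proof Suppose $f$ is holomorphic and decays faster than any exponential in the strip of width $k+1$. Its convolutions with Gaussians lie in $\cS_0$. They converge to $f$ on the strip of width $k$, against every exponential weight.

(1) Restriction $\cE_m\to\cE_0$ is onto by the Hahn--Banach theorem. Let $\eta$ be in its kernel and bounded by $\|\cdot\|_k$. A fixed power of $u_1\cdots u_m$ moves all poles out of the strip of width $k+1$. By approximation, this power kills $\eta$. The same holds for $\hbar^{-1}$.

(2) On $\cS_0$ the last multiplier is injective. Its range is closed, as it consists of the functions vanishing on the hyperplanes $z_n\in\zeta_n+i\hbar\bZ$. So it is onto on $\cE_0$. Let $\eta$ be in its kernel and bounded by $\|\cdot\|_k$. If $f$ vanishes on the finitely many hyperplanes that meet a slightly larger strip, divide $f$ by the multiplier and approximate to get $\eta(f)=0$. By finite interpolation, the kernel is the direct sum over the hyperplanes of the spaces $\cE_0$ in $n-1$ variables. Now induct on $n$.

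(3) This is the Fourier transform of (2), with $\zeta=0$ and $\hbar$ inverted. \qed

Call a holonomic $\bT$-module $P$ {\bf admissible} if $\sS P$ is a holonomic module placed in degree $0$. Part (3) says that $\sS R=R'$. Consider more generally a module induced from a character $e^{2\pi\hbar c}$ of a primitive Lagrangian. By (S1) and (S2) it is admissible, and $\sS$ replaces the character by $e^{2\pi c/\hbar}$.

\begin{lemma}\label{sub} Submodules and quotients of an admissible module $P$ are admissible, and $\sS$ identifies the lattices of submodules of $P$ and $\sS P$. \end{lemma}

\proof Apply Lemma \ref{noether} to $P$ and to $\tilde P=\sS P=(\cE_0\otimes_RP)^\Pi$. We first show that $\tilde P\subset\cM\otimes_RP$. Pairing an element of $\tilde P$ with generators of the $R$-dual of $P$ gives a vector $\eta$ over $\cE_0$ with
\[ \eta(z+iv)=A_v(z)\eta(z)\qquad(iv\in\Pi),\]
where $A_v$ is a matrix over $R$. For $x,\xi\in\bR^n$ let $\phi_{x,\xi}(z)=e^{-(z-x)\cdot(z-x)+i\xi\cdot z}$. Translating both $\eta$ and $\phi_{x,\xi}$ by $iv$ gives
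\[ |\eta(\phi_{x,\xi})|\le C_v\exp(C_v|x|+C|\xi|-\xi\cdot v),\]
with $C$ independent of $v$. So for each $r$, finitely many choices of $v$ give the bound $C_r\exp(C_r|x|-r|\xi|)$. The inversion formula for the windowed Fourier transform converges in $\cS_0$. It expresses $\eta$ as a constant times $\iint\eta(\phi_{x,\xi})\phi_{x,-\xi}\,dx\,d\xi$, which lies in $\cM$.

We therefore have a $\Pi\times\Pi'$-equivariant map
\[ \Xi:\cM\otimes_{R'}\tilde P\to\cM\otimes_RP.\]
The induced map $\cE_0\otimes_{R'}\tilde P\to\cE_0\otimes_RP$ is $R'$-linear. By Lemma \ref{basic}(3) it is an isomorphism on $\mathrm R\Gamma(\Pi,-)$. Apply the Koszul complex of Lemma \ref{basic}(2), which commutes with $\mathrm R\Gamma(\Pi,-)$. Both sides become the $\Pi$-modules induced from the fibers at $\zeta$. Hence $\Xi(\zeta)$ is invertible for every $\zeta$.

Top exterior powers over $R$ and $R'$ are free, and the units of these rings are monomials. So the second derivatives of $\log\det\Xi$ are invariant under $\Pi+\Pi'$, which is dense in $i\bR^n$. They are therefore constant, and $\Pi$-equivariance makes them imaginary. Thus $\det\Xi$ is a unit of $\cM$ and $\Xi$ is an isomorphism. Conversely, by Lemma \ref{basic}(3), the existence of such an isomorphism implies $\sS P=\tilde P$.

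Let $P_1\subset P$ be a submodule of rank $k$ over $R$. It is an $R$-direct summand, since $P/P_1$ is projective. Let $\xi$ generate $\bigwedge^kP_1$. Then $u_j\xi=c_j\prod_lY_l^{a_{jl}}\xi$, and the matrix $a$ is symmetric because the $u_j$ commute. So there is a unit $h=\exp(-\pi i\,z^Taz+\text{linear})$ of $\cM$ for which $h\xi$ is $\Pi$-invariant. Since $\cM^\Pi=R'$, we get $h\xi\in\bigwedge^k\tilde P$. This vector is nonzero and decomposable at every point. It defines an $R'$-direct summand $\tilde P_1$ with $\cM\otimes\tilde P_1=\cM\otimes P_1$. Taking $\Pi$-invariants shows that $\tilde P_1$ is a $\bT'$-submodule. Hence $\sS P_1=\tilde P_1$ and $\sS(P/P_1)=\tilde P/\tilde P_1$. The argument is symmetric in $P$ and $\tilde P$. \qed

For $I\subset\{1,\dots,m\}$ let $\bT_I=(\prod_{j\in I}\mathsf r_j)(\bT)$, and put $P_I=\bT_I\otimes_\cW P$. This is the localization of $P$ at a product $x_I$ of $u_j$'s and $\partial_j$'s. If $\partial_jp=0$ then $\partial_j^ku_j^kp=(1-q)\cdots(1-q^k)p$. Applying this one variable at a time shows that $P=0$ when all $P_I$ vanish. By Lemma \ref{basic}(1) and (S3),
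\be\label{chart} (\sS P)_I=\sS(P_I),\ee
and for a $\bT_I$-module it does not matter whether $\sS$ is taken over $\cW$ or over $\bT_I$.

\begin{lemma}\label{simple} If $P$ is an admissible $\bT_J$-module, then each $P_I$ is admissible. If $P$ is a simple $\cW$-module and $P_\emptyset$ is nonzero and admissible, then $\sS P$ is the unique simple $\cW'$-submodule of $\sS(P_\emptyset)$. \end{lemma}

\proof Let $F_kP$ be a standard filtration. For large $c$, the spaces $x_I^{-k}F_{ck}P$ form a compatible filtration of $P_I$ of growth $O(k^n)$. So $P_I$ is holonomic. For the same reason $(\sS P)_I$ is holonomic, and \eqref{chart} gives the first claim.

Now let $P$ be simple. Then $P\subset P_\emptyset$, so all $P_I$ are admissible by Lemma \ref{sub}, and $\sS P$ lies in degree $0$ by \eqref{chart}. If $P_I\ne0$, then $P_I$ is simple and contains $P$. All localizations of $P_I/P$ are admissible, so $\sS P$ embeds in the simple $\bT_I'$-module $\sS(P_I)$. A nonzero submodule of $\sS P$ therefore has the same localizations as $\sS P$, and equals it. Uniqueness holds because any two nonzero $\cW'$-submodules of a simple $\bT'$-module meet. \qed

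\medskip
We can now prove {\bf Theorem \ref{dual}}.

\proof Adjoin any further variables needed to write $\gamma$ as a word in the generators of $\fG$. Tensor $\cB$ with their quantum torus. Tensor the outer modules with those induced from $u_j=1$ and from $Y_j=1$ respectively. This changes neither tensor product. The anti-automorphism $X_{(k,l)}\mapsto X_{(k,-l)}$ preserves $\cW$, so we can view bimodules as left modules in $2n$ variables.

We claim that the $\bT$-bimodule $\cK$, with right action through $\gamma$, contains a simple admissible sub-bimodule $\cB_\gamma$ with $\sS\cB_\gamma\cong\cB'_\gamma$. It is unique, since nonzero sub-bimodules of $\cK$ meet. For $\gamma=1$ take $\bT$, which is induced from the trivial character of a Lagrangian.

To pass to a general $\gamma$, change the left action by one generator at a time. Symplectic maps and rescalings are covered by (S1) and (S2). For a mutation, consider the bimodule $\mathsf r_j(\bT)\cB_\gamma\subset\cK$. It is admissible by Lemma \ref{simple}, and by \eqref{chart} the functor $\sS$ carries it to its conjugate. By Lemma \ref{sub} the same is true of its socle. This proves the claim.

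The localization $\cB_\emptyset$ is a simple sub-bimodule of $\cK$, so it equals $\cB_\gamma$. Lemma \ref{simple} gives $\sS\cB\cong\cB'$.

Let $T=\cF^r_t\otimes\cF_1$, a simple right module in $2n$ variables, and let $\tilde T$ be its analogue for $s'$ and $\tilde t$. The localization of $T$ is induced from a character of a Lagrangian with values among $-s^{\pm1}$, $t_j$ and $1$. Lemma \ref{simple}, with $\hbar$ and $\hbar^{-1}$ exchanged, gives $\tilde T\otimes^{\mathbb L}\cE\cong T[2n]$, where $\cE$ is our bimodule in $2n$ variables. Hence
\[ T\otimes^{\mathbb L}\cB\;\cong\;\tilde T\otimes^{\mathbb L}\cE\otimes^{\mathbb L}\cB\,[-2n]\;\cong\;\tilde T\otimes^{\mathbb L}\cB'.\]
Take cohomology in degree $0$. \qed

\section{Quantum matrices}\label{mat}

This section identifies quantum matrices with a Fock space and shows that the basic operators on them are coordinates.

We need a form of the quantum group of $GL_N$ that involves only integral powers of $q$ \cite{BW,DD}. The Hopf algebra $U$ has generators $e_i$, $f_i$, $K_j^{\pm1}$, where $K_j$ acts on weight $\mu$ by $q^{\mu_j}$, and
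\[ [e_i,f_i]=\frac{K_i-K_{i+1}}{q-1},\quad \Delta e_i=e_i\otimes1+K_i\otimes e_i,\quad \Delta f_i=1\otimes f_i+f_i\otimes K_{i+1}.\]
The usual generators are $\mathsf E_i=e_is^{-\mu_i}$ and $\mathsf F_i=f_is^{-\mu_{i+1}}$. The two coproducts are conjugate by $s^{\sum_{i>j}\mu_i\nu_j}$, so only the fiber functor has changed. Write $|\mu|=\sum\mu_j$. The $R$-matrix is $s^{-|\mu||\nu|}q^{\sum_{i\le j}\mu_i\nu_j}$ times a triangular series with terms in $U\otimes U$.

Let $\cO=\cO_{GL_N}$ be the dual Hopf algebra. The coefficients $x_{ki}$ of the vector representation $V$ generate a subalgebra $\cO^+$, with relations
\be\label{rel} \begin{gathered} x_{ki}x_{li}=x_{li}x_{ki},\qquad x_{li}x_{kj}=qx_{kj}x_{li}\quad(i<j,\ k\le l),\\ x_{ki}x_{lj}-x_{lj}x_{ki}=(q-1)x_{kj}x_{li}\quad(i<j,\ k<l).\end{gathered}\ee
The determinant is $\det=\sum_\sigma(-q)^{\ell(\sigma)}x_{1\sigma(1)}\cdots x_{N\sigma(N)}$, and minors are defined in the same way. We have $x_{ki}\det=q^{k-i}\det x_{ki}$ and $\cO=\cO^+[\det^{-1}]$. Write $L_x$ for left multiplication by $x$.

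Order monomials by increasing row, and within a row by decreasing column. They form a basis, which identifies $\cO^+$ with the Fock space in $N^2$ variables. Ordering by increasing column instead changes the basis by the Gaussian $q^{\sum_{i<j,\,k\le l}\nu_{kj}\nu_{li}}$.

Let $E_i,F_i,K_j$ denote the left regular action of $(1-q)e_i$, $(1-q)f_i$, $K_j$. Let $\hat E_k,\hat F_k,\hat K_k$ denote the right regular action. Applying the coproduct in these two bases gives $K_j=\prod_ky_{kj}$, $\hat K_k=\prod_jy_{kj}$, and
\be\label{osc}\begin{aligned} E_i&=\sum_ku_{ki}\partial_{k,i+1}\prod_{l<k}y_{li},& F_i&=\sum_ku_{k,i+1}\partial_{ki}\prod_{l>k}y_{l,i+1},\\ \hat F_k&=\sum_iu_{ki}\partial_{k+1,i}\prod_{j<i}y_{kj},& \hat E_k&=\sum_iu_{k+1,i}\partial_{ki}\prod_{j>i}y_{k+1,j}.\end{aligned}\ee
Also
\be\label{Lx} L_{x_{1i}}=u_{1i}\prod_{j>i}y_{1j},\qquad (1-q)L_{x_{k+1,i}}=\hat E_kL_{x_{ki}}-qL_{x_{ki}}\hat E_k.\ee
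So all these operators lie in $\cW=\cW_{N^2,N^2}$. Each sum in \eqref{osc} consists of coordinates $w_k$ that can be ordered so that $w_kw_l=qw_lw_k$ for $k<l$. By Lemma \ref{rules}(1) it is a coordinate.

Let $\cH$ be the algebra of operators on $\cO$ generated by the $L_x$ and the two regular actions. Its generators commute with $\delta=L_{\det}$ up to powers of $q$. It follows that an element vanishing on $\cO^+$ is zero, and that $\cH\subset\cK$. Put $\cD=\cH\cap\cW$. Then $\cH=\cD[\delta^{-1}]$.

\begin{prop}\label{loc} The algebra $\cW$ is a localization of $\cD$, and $\cO=\cH\otimes_\cD\cF$. The right module $\cF^r\otimes_\cD\cH$ is the universal $\cH$-module generated by a vector invariant under both regular actions. \end{prop}

\proof Put $P_k=\sum_iL_{x_{ki}}\partial_{1i}$. Then $P_1=1-\hat K_1$. Since $\hat E_k$ commutes with $\partial_{1i}$, equation \eqref{Lx} gives $P_k\in\cH$ for all $k$. With $S$ the antipode, $\partial_{1i}=\sum_kL_{S(x_{ik})}P_k\in\cD$. So $\cD$ contains
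\[ 1-\sum_{j\ge i}L_{x_{1j}}\partial_{1j}=\prod_{j\ge i}y_{1j}.\]
Inverting these monomials produces all the generators of $\cW$ in the first row.

Suppose a subalgebra of $\cW$ containing $\cD$ contains the generators in the first $k$ rows. These generate a central simple tensor factor of $\cW$. So the subalgebra contains the coefficients of $\hat F_k$ and $\hat E_k$ over that factor, namely $\partial_{k+1,i}$ and $u_{k+1,i}\prod_{j>i}y_{k+1,j}$. Now repeat the previous step. This proves the first claim. The second is the equality $\cO=\cO^+[\det^{-1}]$.

Let $v$ be the generator of $\cF^r$. It is killed by the operators \eqref{osc}, and $vy_{ki}=q^{-1}v$. So $v\otimes\delta^{-N}$ is invariant. By \eqref{rel}, the lexicographically leading part of $L_{x_{ki}}$ is $u_{ki}$ times a monomial in the $y$'s. Hence $x\mapsto vL_x$ is a bijection $\cO^+\to\cF^r$. So $\cF^r\otimes_\cD\cH$ is free of rank one over the operators $L_x$, $x\in\cO$, on the invariant vector. The universal module is cyclic over these operators, so the two coincide. \qed

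\begin{prop}\label{minors} The operators $\delta$, $L_{x_{ii}}$ and $L_{S(x_{ii})}$ are coordinates. \end{prop}

\proof We show by induction on $p$ that left multiplication by a $p\times p$ minor is a coordinate, in quantum matrices of any rectangular shape.

Let $M$ be a minor containing column $i+1$ but not $i$, and let $M'$ be the result of replacing $i+1$ by $i$. By the Leibniz rule, Lemma \ref{doublet} applies to $(E_i,F_i,K_{i+1})$ with $x=L_M$ and $x'=L_{M'}$. For rows $k+1$ and $k$ it applies to $(\hat F_k,\hat E_k,\hat K_{k+1})$ with $x=L_M$ and $x'=L_{M'}\hat K_{k+1}$. By Lemma \ref{rules}(3) with $c=\hat K_k$, this $x'$ is a coordinate exactly when $L_{M'}$ is.

So it suffices to treat the upper left minor. Multiplication by it involves only the first $p$ rows. After a Gaussian change of basis it involves only the first $p$ columns of these. We are reduced to the determinant of a $p\times p$ matrix, and for $p=1$ this is $u_{11}$.

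Let $M_i$ omit row $1$ and column $i$, so that $\det=\sum_i(-q)^{i-1}x_{1i}M_i$. Moving $\det$ past the first row of a monomial gives
\[ L_{\det}=\sum_iw_i,\qquad w_i=(-q)^{i-1}u_{1i}\prod_{j<i}y_{1j}\prod_jy_{1j}^{j-1}\ \otimes\ L_{M_i},\]
where $L_{M_i}$ acts on the remaining rows. The first factor is a coordinate, because $(-1)^{i-1}u_{1i}y_{1i}^{i-1}$ is one. So $w_i$ is a coordinate, by induction and Lemma \ref{rules}(2).

For $i<j$ the first factors commute up to $q^{j-i-1}$. The elements $S(x_{i1})=(-q)^{i-1}M_i\det^{-1}$ commute with each other, which gives $M_iM_j=q^{i-j}M_jM_i$. Thus $w_jw_i=qw_iw_j$, and Lemma \ref{rules}(1) completes the induction.

Finally $S(x_{ii})$ is a principal minor times $\det^{-1}$, and these commute. Apply Lemma \ref{rules}(3) with $c=K_i$. \qed

The next statement combines a version of Saito's formula \cite{Sai} with the description of the ribbon element as the square of a half twist \cite{ST}. Put $\gamma_j=(-1)^{\mu_j}q^{\binom{\mu_j}2}$.

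\begin{prop}\label{ribbon} On finite dimensional $U$-modules, $\theta^{-1}$ is given by a fixed product of operators $\Psi((1-q)e_i)$, $\Psi((1-q)f_i)$ and Gaussians in the weight. \end{prop}

\proof Write $E=(1-q)e_1$ and $F=(1-q)f_1$, and put
\[ \sigma_1=\Psi(E)\gamma_2^{-1}\Psi(F)\gamma_1^{-1}\Psi(E).\]
First let $\sigma_1$ act on the Fock space of a $1\times2$ matrix, where $E=u_1\partial_2$ and $F=u_2\partial_1$. Expanding the series shows that \eqref{db} holds for conjugation by $\Psi(E)$ and $\Psi(F)$, with $x=u_2$ and $x'=u_1y_2$. So $\Psi(E)\gamma_2^{-1}\Psi(F)$ conjugates $u_1y_2$ to $u_2$. By symmetry $\Psi(F)\gamma_1^{-1}\Psi(E)$ conjugates $u_2y_1$ to $u_1$.

Both $u_1$ and $u_1y_1y_2$ commute with $E$. Hence $\sigma_1$ conjugates $u_2y_1$ to $u_1$, and $-u_1y_1y_2$ to $u_2$. It fixes $|0,0\rangle$, so
\[ \sigma_1|k,j\rangle=(-1)^kq^{-jk-\binom k2}|j,k\rangle.\]
Every simple module for the rank one subalgebra is a homogeneous piece of this Fock space tensored with $\det^c$. Tensoring replaces $F$ by $q^cF$ and multiplies $\sigma_1$ by $q^{-c(c-1+j+k)}$.

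The vector $v_j=\mathsf F_1^{(j)}|j+k,0\rangle$ is $s^{cj}|k,j\rangle$ times a scalar symmetric in $j$ and $k$. Lusztig's operator $T_1$ is given by $T_1v_j=(-1)^ks^{-k(j+1)}v_k$ \cite[8.3]{Ja}. Comparing exponents, with $(\mu_1,\mu_2)=(k+c,j+c)$, and doing the same for each $i$, we get
\be\label{Ti} T_i=\sigma_i\;s^{\mu_i^2}q^{-\mu_i}\;s^{\mu_i\mu_{i+1}}.\ee

The $T_i$ satisfy the braid relations. Conjugation by $T_{w_0}^2$ acts on $\mathsf E_i$ and $\mathsf F_i$ as conjugation by $s^{(\mu,\mu)}$ does \cite[Ch.~8]{Ja}. On a highest weight vector $T_{w_0}^2$ acts by $(-s)^{-(\lambda,2\rho)}$. So $\theta^{-1}=T_{w_0}^2s^{-(\mu,\mu)}$.

Substitute \eqref{Ti} and move the functions of the weight to the right. Each pair $i<j$ is crossed twice in the word for $T_{w_0}^2$. So the last factors in \eqref{Ti} combine to $\prod_{i<j}q^{\mu_i\mu_j}$, which is a Gaussian. \qed

\section{The $GL_N$ skein algebra}\label{gl}

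This section relates $\cL=\cL_{GL_N}$ first to $\cL_{SL_N}$ and then to the Fock space.

Let $\cA$ have basis $[h]$, for $h\in H_1(\Sigma;\bZ)$, and product
\be [h][k]=s^{h\cdot k/N}[h+k].\ee
Let $D$ be a stated $GL_N$ diagram on $\Sigma$ with simple colors. Weighting each strand by the degree $|\lambda|$ of its color gives a homology class $h(D)$ and a writhe $w(D)$. Let $\bar D$ be the same diagram with colors restricted to $SL_N$, and let $\bar h$ be $h$ modulo $N$. The following is the analogue of the formula of \cite{FKL}.

\begin{prop}\label{diag} The map $D\mapsto s^{w(D)/N}\bar D\otimes[h(D)]$ is an isomorphism of algebras
\[ \cL\to(\cL_{SL_N}\otimes\cA)_0=\bigoplus_h\cL_{SL_N}^{\bar h}\otimes[h].\]
A mapping class $\varphi$ acts on the right side by $x\otimes[h]\mapsto\varphi(x)\otimes[\varphi_*h]$. The handlebody modules decompose in the same way, with $\cA$ replaced by its module on whose generator the classes $[\mathsf m_i]$ act by $1$. \end{prop}

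\proof On colors of degrees $m$ and $n$, the $GL_N$ braiding is $s^{mn/N}$ times the $SL_N$ braiding. The duality maps agree. So the formula respects the skein relations. It is multiplicative because
\[ w(DD')=w(D)+w(D')+h(D)\cdot h(D').\]
Orientation preserving maps do not change the writhe, which gives the action of $\varphi$. A simple $GL_N$-module is the same as a simple $SL_N$-module with a compatible degree, so Fact \ref{gjs}(1) gives bijectivity. The statement about modules follows from Fact \ref{gjs}(1) and (2). \qed

From now on $\cH$, $\cD$, $\cW$ and $\cF$ denote the $g$th tensor powers of the objects of Section \ref{mat}. Let $\delta_i$ be the determinant in the $i$th factor, and put $\delta=\prod\delta_i$. The module $\cN=\cO^{\otimes g}$ is a sum of tensor products of $2g$ representations, one for each foot. We call them {\bf legs}. The algebra $U$ acts on an even leg by the left regular action. It acts on an odd leg by the right regular action composed with $S$. Let $\pi$ denote the action of $\cL$ on $\cN$.

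\begin{prop}\label{alek} The algebra $\cH$ is obtained from $\pi(\cL)$ by localizing at monomials in the $K_j$ of the legs. Moreover
\[ \cN^r\otimes_\cL\pi(\cL)\cong\cF^r\otimes_\cD\cH.\]
The closed curve $\mathsf l_i$ colored by $W$ acts in the $i$th factor by $L_\chi$, where $\chi=\operatorname{tr}_W(\kappa\,\cdot)$ and $\kappa=(-s)^{2\rho}$. In particular $\pi(1\otimes[N\mathsf l_i])=\delta_i$. \end{prop}

\proof Let $\beta_k$ be the arc from the gate around the first $k$ feet. Colored by $W$ and stated, it acts by a matrix entry of the double braiding of $W$ with the first $k$ legs. This is an element of $U$ acting diagonally on those legs. By triangularity, the lowest weight entry is $\prod K_j^{\lambda_j}$, where $\lambda$ is the lowest weight of $W$. The span of these operators is stable under the adjoint action. So after inverting these monomials we obtain every $K_j^{\pm1}$, $e_i$ and $f_i$ acting on the first $k$ legs. As $k$ varies, we obtain $U$ on each leg.

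The algebra $\cL$ is generated by the $\beta_k$ and by arcs $\alpha_i$ that run from the gate to $\mathsf l_i$, go around it, and return. With state $x\in W^*\otimes W$, the arc $\alpha_i$ braids $x$ past the first $2i-1$ legs and inserts it between legs $2i-1$ and $2i$. The insertion is $L_x$. Since $W^*\otimes W$ has degree $0$, this braiding and its inverse involve only elements of $U$. This proves the first claim. For invariant $x$ the braiding is trivial, which proves the claim about $\mathsf l_i$.

By Fact \ref{gjs}(2), $\cN^r\otimes_\cL\pi(\cL)$ is the quotient of $\pi(\cL)$ by the right ideal that makes the $\beta_k$ act on $1$ by the counit. Let $K$ be one of the inverted monomials. Each $x\in\pi(\cL)$ satisfies a relation $\sum_{j=0}^dp_jK^jxK^{d-j}=0$ with $p_d\neq0$. In the quotient this reads $x\sum p_jK^{d-j}=0$. So $K$ acts bijectively, and the quotient is unchanged by localization. It is therefore the universal module of Proposition \ref{loc}. \qed

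\begin{theorem}\label{mcg} Let $\varphi$ be a product of twists along the curves $\mathsf m_i$, $\mathsf c_i$, $\mathsf l_i$. There is an automorphism $\gamma$ of $\cK$, lying in $\fG$, with $\gamma\circ\pi=\pi\circ\varphi$. \end{theorem}

\proof It suffices to treat a single twist, in either direction.

The twists along $\mathsf m_i$ and $\mathsf c_i$ extend over $H$. They act on $\cN$ by $\theta^{\pm1}$, on leg $2i$ and on the pair of legs $2i$, $2i+1$ respectively. On an odd leg, $(1-q)e_j$ and $(1-q)f_j$ act by $-\hat E_j\hat K_j^{-1}$ and $-\hat K_{j+1}^{-1}\hat F_j$. Use \eqref{osc}, the coproduct and Lemma \ref{rules}. In both cases $(1-q)e_j$ and $(1-q)f_j$ act as sums of coordinates $w_k$ of the kind allowed in Lemma \ref{oper}, with $w_kw_l=qw_lw_k$ for $k<l$.

For such sums $\Psi(\sum w_k)=\prod\Psi(w_k)$, by Sch\"utzenberger's identity. So by Proposition \ref{ribbon}, Lemma \ref{oper} applies to $\theta^{\pm1}$. For $x\in\cL$ and large $r$, both $\delta^r\pi(x)$ and its conjugate by $\theta^{\pm1}$ lie in $\cD$. This settles these twists.

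Now consider $\mathsf l=\mathsf l_i$, and work in the $i$th factor. We claim that the series
\[ \Theta=\Psi(zx_{11})\Psi(zx_{22})\cdots\Psi(zx_{NN})\in\cO[[z]]\]
is cocommutative, that is, the left and right actions of $U$ agree on it. Only the factors $j$ and $j+1$ are affected by $e_j$ and $f_j$, so let $N=2$. We use \eqref{rel} and $\Psi(x)=(1-x)\Psi(qx)$. Both $E_1\Theta$ and $\hat E_1\Theta$ equal $-z\Psi(qzx_{11})\Psi(qzx_{22})x_{21}$. Both $F_1\Theta$ and $\hat F_1\Theta$ equal $-zx_{12}\Psi(qzx_{11})\Psi(qzx_{22})$. This proves the claim, and $S(\Theta)$ is then cocommutative too.

Put $w_j=\kappa_jL_{x_{jj}}$ and $\bar w_j=\kappa_j^{-1}L_{S(x_{jj})}$, where $\kappa_j=(-s)^{N+1-2j}$. These are coordinates by Proposition \ref{minors}. Translate $\Theta$ and $S(\Theta)$ by the group-like element $\kappa$. By Proposition \ref{alek}, the coefficients of
\be\label{halves} \Psi(zw_1)\cdots\Psi(zw_N)\quad\text{and}\quad\Psi(z\bar w_N)\cdots\Psi(z\bar w_1)\ee
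are combinations of colored copies of $\mathsf l$. Define elements of $\fG$ by
\[ \psi=\psi_{-sw_1}\cdots\psi_{-sw_N},\qquad \bar\psi=\psi_{-s\bar w_N}\cdots\psi_{-s\bar w_1},\qquad \gamma=\psi^{-1}\bar\psi^{-1}.\]
Embed $\cK$ in $\cK((z))$ by $x\mapsto z^{\deg x}x$ on homogeneous elements. By \eqref{taupsi}, $\psi$ becomes conjugation by the first series in \eqref{halves}, with $z$ replaced by $-sz$. The opposite grading does the same for $\bar\psi$ and the second series. Hence $\gamma$ fixes the image of every skein disjoint from $\mathsf l$.

The arc $\beta_{2i-1}$ meets $\mathsf l$ once. Let $\beta$ be this arc colored by $V$, with the state for which $Y=\pi(\beta)$ is $K_N$ on the first $2i-1$ legs. Then $Y$ commutes with $w_j$ and $\bar w_j$ for $j<N$, while
\[ w_NY=qYw_N,\qquad \bar w_NY=q^{-1}Y\bar w_N.\]
The $V$-colored curve $\mathsf l$ acts by $w=\sum w_j$, and its reverse acts by $\bar w=\sum\bar w_j$. The crossing of $\mathsf l$ over $\beta$ is positive, because $\delta_iY=qY\delta_i$.

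Let $\varphi$ be the twist along $\mathsf l$ that sends $\beta$ to the oriented smoothing of this crossing, and put $Y_k=\pi(\varphi^k\beta)$. On $V\otimes V$ the braiding minus its inverse is $s-s^{-1}$. Therefore
\[ [w,Y_k]=(s-s^{-1})Y_{k+1},\qquad [\bar w,Y_k]=-(s-s^{-1})Y_{k-1}.\]
So $Y_1=sYw_N$ and $Y_{-1}=s^{-1}Y\bar w_N$. Now \eqref{taupsi} gives
\[ \psi^{-1}(Y)=Y_0+Y_1,\qquad \bar\psi(Y)=Y_0+Y_{-1}.\]
Thus $\gamma(Y_{-1}+Y_0)=Y_0+Y_1$. Since $\gamma$ fixes $w$, the element $x=\gamma(Y_{-1})-Y_0$ satisfies $(s-s^{-1})x+[w,x]=0$. As $w$ has degree one, the lowest term of $x$ in $\cK((z))$ vanishes. Hence $x=0$ and $\gamma(Y_0)=Y_1$.

The elements of $\cL$ on which $\gamma\pi=\pi\varphi$ form a subalgebra closed under taking inverses of units. It is $U$-stable, because the diagonal action of $U$ comes from $\beta_{2g}$ and so is fixed by $\gamma$. The state of $\beta$ generates $V^*\otimes V$ as a $U$-module. So this subalgebra contains $\beta_{2i-1}$ with all colors and states. That arc extends to a system of $2g$ disjoint arcs in which the others miss $\mathsf l$. By Fact \ref{gjs}(1) the subalgebra is all of $\cL$. \qed

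\section{The isomorphism between $\Sk_G(M)$ and $\Sk_{G^\vee}(M)$}\label{proof}

In this section the isomorphism of Proposition \ref{diag} is carried from the Heegaard surface to the three-manifold.

\begin{theorem}\label{main} Let $G$ be a connected semisimple group whose simple factors are all of type $A$. For every closed oriented three-manifold $M$, the vector spaces $\Sk_G(M)$ and $\Sk_{G^\vee}(M)$ are isomorphic. \end{theorem}

We may assume that $M$ is connected. The function $d$ for a product of groups is the product of the functions for the factors. The constant in Proposition \ref{count} is symmetric in $C$ and $C^\perp$. So Theorem \ref{main} follows from the next statement.

\begin{theorem}\label{refined} For $\tilde G=SL_N$ and all $a,b\in H_1(M;\bZ_N)$, we have $d(a,b)=d(-b,a)$. \end{theorem}

\proof Take $s$ as in Section \ref{double}, with $s^{1/N}=e^{\pi i\hbar^2/N}$. Choose the field automorphism so that it fixes algebraic numbers and sends $s^{1/N}$ to $e^{-\pi i/(N\hbar^2)}$.

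The manifold $M$ has an open book with planar page \cite[10.K]{Ro}. So we can choose the gluing map $\varphi$, a product of twists as in Theorem \ref{mcg}, with
\[ \varphi_*\mathsf l_i=\mathsf l_i,\qquad \varphi_*\mathsf m_i=\mathsf m_i+\sum_jB_{ij}\mathsf l_j.\]
Here $B$ is symmetric, and $H_2(M;\bZ_N)$ is its kernel modulo $N$.

\medskip
{\bf Moving the Lagrangians.} Adjoin an auxiliary torus $\bT_g$ with lattice $\Lambda$. Let $\Gamma=H_1(\Sigma;\bZ)\oplus\Lambda$. Give it the form $\omega$ that is $1/N$ times the intersection form on the first summand and $\langle\ ,\ \rangle$ on the second. By Proposition \ref{diag},
\[ \hat\cL=\cL\otimes\bT_g=\bigoplus_{h\in\Gamma}\cL_{SL_N}^{\bar h}\otimes[h],\qquad [h][k]=s^{\omega(h,k)}[h+k].\]
We tensor $\cH$, $\cD$ and $\cW$ with $\bT_g$ without changing their names.

Let $\ell_1=\bZ^g\oplus\bZ^g$ be spanned by the $\mathsf m_i$ and the exponents of the auxiliary $Y_j$. The span $\ell^*$ of the $N\mathsf l_i$ and the exponents of the auxiliary $u_j$ is its dual lattice. A rational symmetric form $\Omega$ on $\ell_1$ defines a symplectic map $\phi_\Omega$ that fixes $\ell^*$ and sends $x\in\ell_1$ to $x+\Omega x$. With a suitable sign in the duality, $\varphi_*\oplus1=\phi_{\Omega_0}$ for the form $\Omega_0(x,y)=x^TBx/N$.

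Let $B_1$ be a nonsingular matrix of the form $B+rN\cdot\mathrm{Id}$, with $r\in\bZ$. Let the columns of $J$ be a basis of $\{x\in\bZ^g:Bx\in N\bZ^g\}$. Put
\be\label{Omega} \Omega(x,y)=\tfrac1N(x-Jy)^TB_1(x-Jy),\qquad \phi=\phi_\Omega,\qquad \ell_2=\phi(\ell_1).\ee
The matrix of $\Omega-\Omega_0$ is integral. So
\[ \hat\varphi(x\otimes[h])=\varphi(x)\otimes[\phi h]\]
is an automorphism of $\hat\cL$. It differs from $\varphi\otimes1$ by transvections along basis vectors $\lambda$ of $\ell^*$ and sums of two distinct ones. For these $\lambda$, the element $\pi([\lambda])$ is a coordinate by Proposition \ref{minors} and Lemma \ref{rules}(2). The transvection is $\tau_{\pi([\lambda])}$. So by Theorem \ref{mcg}, $\hat\varphi$ induces an automorphism $\gamma$ of $\cK$ lying in $\fG$.

By \eqref{Omega}, the lattice $\ell_0=\ell_1\cap\ell_2$ is $\{(Jy,y):y\in\bZ^g\}$. It maps onto $H_2(M;\bZ_N)$, and it maps isomorphically onto the second summand of $\ell_1$.

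\medskip
{\bf Isolating $d(a,b)$.} For $t\in(\bC^*)^g$ let $\cN^r_t$ and $\cN_t$ be the tensor products of $\cN^r$ and $\cN$ with the $\bT_g$-modules induced from $Y_j=t_j$. Put
\[ \mathcal V_t=\cN^r_t\otimes_{\hat\cL}{}^{\hat\varphi}\cN_1.\]
View $t$ as a character of $\ell_0$. The algebra $\hat\cL$ is strongly graded by $\Gamma$, and its degree zero part is that of $\cL_{SL_N}$. Apply \eqref{graded}. The summand indexed by $h$ is the $SL_N$ space indexed by $\bar h$, tensored with a line. An element $k\in\ell_0$ acts on this line by $t(k)q^{\omega(h,k)}$.

Lift $a$ and $b$ to $H_1(\Sigma;\bZ)$ and define $t=t(a,b)$ by
\[ t(k)=q^{-\omega(a,k)}e^{-2\pi i\omega(b,k)}\qquad(k\in\ell_0).\]
On the $SL_N$ spaces $\ell_0$ acts through a finite group, and $q$ is not a root of unity. So a summand has coinvariants only if $\omega(h-a,\ell_0)=0$. The number of such classes $h$ is $c=[\ell_0^\perp:\ell_1+\ell_2]$, which is finite and independent of $a$ and $b$. Since $\ell_0$ maps onto $H_2(M;\bZ_N)$, each of them has the same image as $a$ in $H_1(M;\bZ_N)$, and each contributes $d(a,b)$. Hence
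\be\label{Vt} \dim\mathcal V_{t(a,b)}=c\,d(a,b).\ee

\medskip
{\bf Passing to the Fock space.} Write $\bar\cL=\pi(\hat\cL)$, so that $\gamma(\bar\cL)=\bar\cL$. By Propositions \ref{loc} and \ref{alek},
\[ \mathcal V_t\cong\cF^r_t\otimes_\cW\cB\otimes_\cW\cF_1,\qquad \cB=\cW\otimes_\cD\cH\otimes_{\bar\cL}\gamma(\cH)\otimes_{\gamma(\cD)}\gamma(\cW).\]
Each of the three tensor products in $\cB$ is a localization of a submodule of $\cK$. So multiplication embeds $\cB$ in $\cK$. Its image is $\cW\bar\cL\gamma(\cW)$, since the monomials inverted in Proposition \ref{alek} are units of $\cW$.

We claim that $\cB$ is simple. Let $\cB_0$ be a nonzero sub-bimodule and put $I=\cB_0\cap\bar\cL$. We have $\bar\cL=(\bar\cL\cap\cD)[\delta^{-1}]$, so clearing denominators shows that $I\ne0$. It is stable under $\bar\cL\cap\cD$ on the left and under $\gamma(\bar\cL\cap\cD)$ on the right.

The matrix $B_1J$ is nonsingular. So by \eqref{Omega} some positive power $\delta^p$ is a scalar times $\xi\,\gamma(\xi')$, where $\xi$ and $\xi'$ are monomials of $\bT_g$. Thus $I$ is stable under $\gamma(\xi')$ on the left and under $\gamma(\xi')^{\pm1}$ on the right. Conjugation by $\gamma(\xi')$ is diagonalizable on $\bar\cL$, so it maps $I$ onto itself. Hence $I$ is stable under $\gamma(\xi')^{-1}$ on the left, and therefore under $\delta^{-1}$. Since $\gamma(\delta)=\delta$, the same argument with $\xi$ applies on the right. So $I$ is a two-sided ideal of $\bar\cL$.

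It follows that $\cH I$ is an ideal of $\cH$, and that $\cW(\cH I\cap\cD)$ is a nonzero ideal of the simple algebra $\cW$. So $1\in\cW\cH I=\cW I\subset\cB_0$. Thus $I=\bar\cL$ and $\cB_0=\cB$, which proves the claim.

\medskip
Theorem \ref{dual} now applies, with $\alpha=-\omega(a,\cdot)$ and $\beta=-\omega(b,\cdot)$ on $\ell_0\cong\bZ^g$. The character $\tilde t$ is the conjugate of $t(-b,a)$ under the field automorphism. Conjugation preserves dimension, so $\mathcal V_{t(a,b)}$ and $\mathcal V_{t(-b,a)}$ have the same dimension. Equation \eqref{Vt} gives $d(a,b)=d(-b,a)$. \qed

\subsection{Limits of the method}
The isomorphism in Theorem \ref{main} comes from an equality of dimensions. We do not show that it can be chosen independently of the Heegaard splitting, or equivariantly for diffeomorphisms of $M$.

Type $A$ is used in Section \ref{mat}. There $GL_N$ is the complement of a hypersurface in a vector space, and this is what makes the handlebody module a localized Fock space. We have no substitute for other simple groups, and the argument says nothing about the conjecture for them.

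\end{document}
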